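# Future stability and isotropisation of Milne spacetimes for the massless Einstein–Vlasov system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Milne spacetime over any closed hyperbolic manifold of dimension $n\ge3$ is future nonlinearly stable for the massless Einstein–Vlasov system. We assume no symmetry and no restriction on the momentum support. Every light ray is unstable in this setting, and derivatives of the distribution function grow faster than the expansion dilutes the matter. We overcome this by commuting with modified symplectic gradients of weights that contract along the null geodesic flow.

The rescaled metric converges with all its derivatives at the linearised vacuum rate. The rescaled energy-momentum tensor converges with all its derivatives to that of a homogeneous radiation fluid. As a consequence, the spatially compact, negatively curved FLRW universes filled with collisionless radiation are future stable.

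## 1. Introduction

This article concerns the late-time behaviour of a universe filled with photons that interact only through gravity. Such a universe solves the *massless Einstein–Vlasov system*

$$\mathrm{Ric}(\bar g)=\mathrm T[f],\qquad \mathbb X_{\bar g}f=0,\qquad \mathrm T[f]_{\mu\nu}=\int_{\mathcal P_x}f\,p_\mu p_\nu\,\mathrm d\mu_{\mathcal P_x}.\tag{EV}$$

Here $f\ge0$ is a function on the bundle $\mathcal P$ of future-directed null covectors, and $\mathbb X_{\bar g}$ is the geodesic spray. We have set $8\pi G=1$ and used that $\mathrm T[f]$ is trace-free.

Fix a closed connected manifold $(M,\gamma)$ of dimension $n\ge3$ and sectional curvature $-1$. The *Milne spacetime*

$$\big((0,\infty)\times M,\ -\mathrm dt^2+t^2\gamma\big)$$

solves (EV) with $f=0$. It is the late-time limit of the expanding FLRW solutions over $M$. We show that it attracts all nearby solutions, and that the radiation becomes homogeneous and isotropic.

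### 1.1. State of the art on the future stability of cosmological solutions

**Near Milne spacetimes.** Andersson and Moncrief [AM04, AM11] proved stability in vacuum. The result closest to ours is due to Andersson and Fajman [AF20], who treat *massive* Vlasov matter with compact momentum support in dimension $3+1$. Barzegar and Fajman [BF20] extended it to charged particles. A massive particle travels only a finite distance in $(M,\gamma)$, so the instability of the geodesic flow plays no role in these works.

**Massless particles.** Stability without symmetry is known for Minkowski space [Tay17, BFJST21] and for de Sitter space [JTV21]. For cosmological solutions whose expansion does not accelerate, the available results assume symmetry. Taylor [Tay24] treats spherically symmetric perturbations of the flat FLRW solution on $\mathbb R^3$, and Barzegar [Bar21] treats homogeneous models. Fajman and Urban [FU24] need no symmetry, but they study the contracting direction in the presence of a scalar field.

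### 1.2. Vlasov equations and hyperbolic flows

Our starting point is the commutation method of Bigorgne and Velozo Ruiz [BV25] for the linear massless Vlasov equation on Schwarzschild. They take a weight that contracts along the flow and commute with its symplectic gradient. They then correct this vector field in the momentum direction by solving a damped transport equation. Unstable vector fields were used earlier for linear Vlasov fields on hyperbolic space [VV23].

On compact manifolds with Anosov geodesic flow, Chaubet, Han-Kwan and Rivière [CHR24] prove convergence to equilibrium for nonlinear Vlasov equations with a smooth interaction kernel. The suggestion that chaotic geodesic motion smooths out a compact hyperbolic universe comes from the physics literature [LMP82, CSS96]. Fajman and Urban [FU26] recently noted that homogenisation of the matter is not well understood for the Einstein–Vlasov system.

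### 1.3. The main results

#### 1.3.1. Initial data and gauge

We identify vectors and covectors using $\gamma$. Unless indicated otherwise, $\nabla$, $\Delta$, traces and norms refer to $\gamma$. Let $\mathcal S$ be the unit sphere bundle of $M$, with points $z=(x,v)$ and Liouville measure $\mathrm d\sigma=\mathrm dv\,\mathrm dx$.

An *initial data set* is a smooth solution $(g_0,K_0,f_0)$ of the constraint equations on $M$, with $f_0\ge0$ defined on $T^*M\setminus0$, such that

$$F_0(x,v):=\int_0^\infty f_0(x,rv)\,r^n\,\mathrm dr$$

is finite and smooth on $\mathcal S$. A Planck spectrum is allowed. The Milne data at $t=1$ are $(\gamma,\gamma,0)$.

We write the spacetime metric as

$$\bar g=e^{2T}\big(-N^2\mathrm dT^2+g_{ab}(\mathrm dx^a+\beta^a\mathrm dT)(\mathrm dx^b+\beta^b\mathrm dT)\big),\tag{1.1}$$

and the second fundamental form of the slices as $e^T(g+\Sigma)$. In the *CMCSH gauge* [AM03], $\mathrm{tr}_g\Sigma=0$ and the identity $(M,g)\to(M,\gamma)$ is harmonic. Milne corresponds to $T=\log t$ and $(g,\Sigma,N,\beta)=(\gamma,0,1,0)$. With $\nu$ the future unit normal, the rescaled matter terms are

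$$\mathfrak m=(\rho,j,S):=\big(e^{2T}\mathrm T(\nu,\nu),\ -e^T\mathrm T(\nu,\cdot)|_{TM},\ \mathrm T|_{TM}\big).$$

#### 1.3.2. Statement of the main results

**Theorem 1.1 (Future stability).** *There exist $s_*\in\mathbb N$ and $\varepsilon>0$, depending only on $(M,\gamma)$, with the following property. Let an initial data set satisfy*

$$\|g_0-\gamma\|_{H^{s_*}}+\|K_0-\gamma\|_{H^{s_*}}+\|F_0\|_{H^{s_*}(\mathcal S)}\le\varepsilon.\tag{1.2}$$

*Then its maximal globally hyperbolic development is future causally geodesically complete. The future of a suitable Cauchy hypersurface is $[0,\infty)\times M$, with metric (1.1) in CMCSH gauge. For every $s\in\mathbb N$ there is $C_s$, depending on the data, such that*

$$\|g-\gamma\|_{H^s}+\|\Sigma\|_{H^s}\le C_s(1+T)e^{-T},\qquad \|N-1\|_{H^s}+\|\beta\|_{H^s}\le C_s(1+T)^2e^{-2T}.\tag{1.3}$$

**Theorem 1.2 (Isotropisation).** *There is $c_0>0$, depending only on $(M,\gamma)$, such that for each solution of Theorem 1.1 and every $s\in\mathbb N$,*

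$$\big\|e^{(n-1)T}(\rho,j,S)-\rho_\infty\big(1,0,\tfrac1n\gamma\big)\big\|_{H^s}\le C_se^{-c_0T}.\tag{1.4}$$

*Here $\rho_\infty$ is a constant, positive unless $f=0$. Moreover, there is a function $f_\infty$ on $(0,\infty)$ such that $f(T,x,k)\to f_\infty(|k|)$ when tested against any element of $C_c(T^*M\setminus0)$.*

**Corollary 1.3 (FLRW solutions).** *Consider an expanding solution of (EV) of the form $\bar g=-\mathrm dt^2+a(t)^2\gamma$, $f=f_*(|k|)$, with arbitrarily large energy density. Let $(g_0,K_0,F_0)$ be sufficiently close to its data in a sufficiently high Sobolev norm. Then, after a constant rescaling, the development satisfies the conclusions of Theorems 1.1 and 1.2.*

To our knowledge, these are the first future stability results without symmetry for (EV), in dimension at least $3+1$, near a cosmological solution whose expansion does not accelerate. Flat or non-compact spatial geometries are not treated here.

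**Remark 1.4.** For $n=3$ and data already in CMCSH gauge, smallness in $H^5\times H^4\times(H^4\cap C^1)$ suffices; see Proposition 6.1. The first rate in (1.3) is that of the linearised vacuum equations. Indeed, for $n=3$, any trace-free Codazzi tensor $u_0$ gives the linearised solution $Te^{-T}u_0$. We do not optimise $c_0$.

### 1.4. Difficulties of the problem

On Milne, light rays follow the geodesic flow of $(M,\gamma)$ for an infinite time $T$. This flow is Anosov with Lyapunov exponent $1$. Every ray is therefore trapped and unstable, and there is no dispersion. This causes two problems.

**(a) Growth of derivatives.** In general, $m$ derivatives of $f$ grow like $e^{mT}$, while the expansion provides only the factor $e^{-(n-1)T}$ in $\mathfrak m$. For $n=3$, the usual Sobolev estimates thus give no decay of $\mathfrak m$ in $H^2$, and exponential growth beyond. Yet $H^2$ is the lowest integer regularity at which the classical energy estimates close.

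**(b) Loss of derivatives.** The vector fields adapted to the perturbed flow depend on the metric. Using them to estimate $\mathfrak m$ costs one more derivative of $g$ than the Einstein equations provide.

### 1.5. Ideas and strategy of the proof

**Step 1: Contracting weights.** On the universal cover there is a vector-valued analogue $\varphi_-$ of the trapping weight of [BV25]. Its symplectic gradients span the weak unstable distribution, which projects onto $TM$. Derivatives in these directions do not grow exponentially, and they control all derivatives of velocity averages.

**Step 2: Modified vector fields.** On the perturbed spacetime we add a vertical correction, determined by a damped transport equation. Unlike in [BV25], this equation is nonlinear, and its solution straightens the flow exactly. The construction is a time-dependent form of Anosov's structural stability [Ano67]. It exhibits the matter as a superposition of null dusts without caustics, a point of view familiar from the work of Huneau and Luk [HL24]. This solves (a).

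**Step 3: One arbitrary derivative.** We differentiate the Vlasov equation once in all directions, and only afterwards use the modified fields. This saves the missing derivative at the price of one factor $e^T$. The remaining factor $e^{-(n-2)T}$ still decays, which solves (b).

**Step 4: Closing the estimates.** We estimate the metric by a variant of the corrected energies of [AM11]. The full system obeys one differential inequality at each order of regularity. Exponential mixing of the geodesic flow then gives Theorem 1.2.

### 1.6. Structure of the article

- **Section 2** writes the equations.
- **Section 3** introduces the weights and the commutation vector fields.
- **Section 4** modifies these fields and estimates the Vlasov field.
- **Section 5** estimates the metric.
- **Section 6** proves global existence and completeness.
- **Section 7** proves isotropisation and the decay rates.
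- **Appendix A** contains the local theory.

## 2. Preliminaries

Constants, including those implicit in $\lesssim$, may depend on $(M,\gamma)$, on the order of regularity and on a parameter $\delta$. In Section 7 they may also depend on the data. The time derivative of a norm is understood as an upper Dini derivative.

### 2.1. The Einstein equations

Set $u=g-\gamma$ and $q=(u,N-1,\beta)$. Let $\Gamma=\nabla^g-\nabla$ be the difference of the two connections. The harmonic condition reads $g^{ab}\Gamma^c_{ab}=0$. The ADM equations become

$$(\partial_T-\mathcal L_\beta)g=2N\Sigma+2(N-1)g,\tag{2.1}$$

$$\begin{aligned}(\partial_T-\mathcal L_\beta)\Sigma={}&-\big(1+(n-2)N\big)\Sigma-N\big(\mathrm{Ric}(g)+(n-1)g\big)\\&+\nabla^g\mathrm dN-(N-1)g+2N\Sigma g^{-1}\Sigma+NS.\end{aligned}\tag{2.2}$$

The lapse and shift satisfy

$$(-g^{ab}\nabla_a\nabla_b+n)(N-1)=-N\big(|\Sigma|_g^2+\rho\big),\tag{2.3}$$

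$$\mathcal B_g\beta^c=(n-2)g^{ca}\partial_aN-2\Sigma^{ca}\partial_aN+2N\Sigma^{ab}\Gamma^c_{ab}+2Ng^{ca}j_a.\tag{2.4}$$

Here the indices of $\Sigma$ are raised with $g$, and

$$\mathcal B_g\beta^c:=g^{ab}\nabla_a\nabla_b\beta^c-g^{ab}\gamma_{ab}\beta^c+g^{ca}\gamma_{ab}\beta^b .$$

Equation (2.3) is the Raychaudhuri equation. Equation (2.4) is the time derivative of the harmonic condition, combined with the momentum constraint $\mathrm{div}_g\Sigma=-j$. The harmonic condition also gives [AM03]

$$\mathrm{Ric}(g)+(n-1)g=-\tfrac12g^{ab}\nabla_a\nabla_bu-u+(\mathrm{tr}\,u)\gamma+Q(u,\nabla u),\tag{2.5}$$

where $Q$ is smooth and vanishes to second order at the origin.

### 2.2. The Vlasov equation on the sphere bundle

A future-directed null covector is determined by its restriction $k\in T^*M\setminus0$ to the slice. Light rays, parametrised by $T$, are the trajectories of the Hamiltonian $H=N|k|_g-\beta^ak_a$. Splitting $T(T^*M)$ into horizontal and vertical parts by means of $\nabla$, the Vlasov equation reads

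$$\partial_Tf+A^a\nabla^{\rm hor}_af+B_a\partial_{k_a}f=0,\qquad A=\partial_kH,\quad B=-\nabla^{\rm hor}H.\tag{2.6}$$

This flow commutes with dilations in $k$. Hence

$$\mathbf F(T,x,k):=\int_0^\infty f(T,x,rk)\,r^n\,\mathrm dr$$

also solves (2.6), and it is homogeneous of degree $-n-1$. Let $F$ be its restriction to $\mathcal S$. Polar coordinates give

$$\mathfrak m=e^{-(n-1)T}\int_{\mathcal S_x}F\,\mathcal W(v,g)\,\mathrm dv,\qquad \mathcal W(v,g)=\sqrt{\frac{\det\gamma}{\det g}}\,\Big(|v|_g,\ v,\ \frac{v\otimes v}{|v|_g}\Big).\tag{2.7}$$

On $\mathcal S$, the coefficients $A=A(v,q)$ and $B=B(v,q,\nabla q)$ are smooth functions of their arguments, with $A(v,0)=v$ and $B(v,q,0)=0$. Put

$$\Pi_v=\mathrm{Id}-v\otimes v,\qquad \mathbb X=A^{\rm hor}+(\Pi_vB)^{\rm ver},\qquad \kappa=\langle B,v\rangle .$$

Let $\Phi_T$ be the flow of $\mathbb X$ on $\mathcal S$, and set $\alpha_T(z)=\int_0^T\kappa(T',\Phi_{T'}z)\,\mathrm dT'$. A particle with direction $z$ and $|k|=r$ at time $0$ has direction $\Phi_Tz$ and $|k|=re^{\alpha_T(z)}$ at time $T$. This fact and Liouville's theorem give

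$$F(T,\Phi_Tz)=e^{(n+1)\alpha_T(z)}F(0,z),\qquad \mathrm{div}\,\mathbb X=-n\kappa.\tag{2.8}$$

When $q=0$, the field $\mathbb X$ is the geodesic vector field $\mathbb X_0=v^{\rm hor}$. We denote its flow by $\Phi^0_T$.

## 3. Weight functions and commutation vector fields

### 3.1. The contracting weights

View the universal cover $\mathbb H^n$ as the unit hyperboloid in $\mathbb R^{1,n}$, and set $\varphi_-=|k|x-k\in\mathbb R^{1,n}$. Unit speed geodesics satisfy $\ddot x=x$, so

$$\mathbb X_0\varphi_-=-\varphi_- .$$

Since $\nabla^2x^\mu=x^\mu\gamma$, the symplectic gradient of the component $\varphi_-^\mu$ projects to the sphere bundle as $\widehat Z$, with $Z=x^\mu v-\nabla x^\mu$ and

$$\widehat Z:=Z^{\rm hor}+(\Pi_vZ)^{\rm ver}.$$

The individual weights do not descend to $M$, but the lift $Z\mapsto\widehat Z$ does. Note that $\widehat v=\mathbb X_0$.

A *tensor on $\mathcal S$* will mean a section of the pull-back of a tensor bundle of $M$. For such a tensor $W$, we define $\mathcal D_ZW=\nabla_{\widehat Z}W$ using the pull-back connection.

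**Lemma 3.1.**

(a) *The lifts $\widehat Z$ are tangent to a smooth foliation of $\mathcal S$ whose leaves cover $M$. On each leaf, $\mathcal D$ is the Levi-Civita connection of $\gamma$. Moreover $\mathcal Dv=\Pi_v$.*

(b) *For every tensor $W$ on $\mathcal S$,*
$$\nabla_a\int_{\mathcal S_x}W\,\mathrm dv=\int_{\mathcal S_x}\big(\mathcal D_aW-(n-1)v_aW\big)\,\mathrm dv.$$

(c) *For $Z=Z(x,v)$, we have $\mathrm{div}\,\widehat Z=\mathcal D_aZ^a-(n-1)\langle v,Z\rangle$. In particular $\mathrm{div}\,\widehat v=0$.*

*Proof.* (a) For a future null vector $\xi$, the Busemann function $\ell_\xi=\log(-x\cdot\xi)$ satisfies $|\mathrm d\ell_\xi|=1$ and $\nabla^2\ell_\xi=\gamma-\mathrm d\ell_\xi\otimes\mathrm d\ell_\xi$. The map $(x,[\xi])\mapsto(x,\mathrm d\ell_\xi(x))$ is a diffeomorphism from $\mathbb H^n\times\mathbb S^{n-1}$ onto the sphere bundle of $\mathbb H^n$, with inverse given by $[\xi]=[\varphi_-]$. By the formula for the Hessian, the tangent vector to the graph of $\mathrm d\ell_\xi$ above $Z$ is $\widehat Z$. These graphs are the leaves.

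(b) Parallel transport preserves $\mathrm dv$, so the left-hand side equals $\int\nabla_a^{\rm hor}W\,\mathrm dv$. The field $v\mapsto\Pi_ve_a$ on the unit sphere has divergence $-(n-1)v_a$. Integrating by parts gives the claim.

(c) Apply (b) to $\phi Z^a$, for an arbitrary function $\phi$ on $\mathcal S$, contract, and integrate over $M$. ∎

### 3.2. The energy space

We use the norms

$$\|W\|_m^2=\sum_{i\le m}\|\mathcal D^iW\|^2_{L^2(\mathcal S)},\qquad |W|_m=\sum_{i\le m}\sup_{\mathcal S}|\mathcal D^iW| .$$

For tensors independent of $v$, they are equivalent to the $H^m$ and $W^{m,\infty}$ norms on $M$. By Lemma 3.1(b),

$$\Big\|\int_{\mathcal S_x}W\,\mathrm dv\Big\|_{H^m}\lesssim\|W\|_m.\tag{3.1}$$

In the charts $(x,[\xi])$ above, $\|\cdot\|_m$ is equivalent to the norm of $L^2_\xi H^m_x$. We may therefore apply the usual Moser inequalities for each $\xi$ and then integrate in $\xi$. This gives

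$$\big\||\mathcal D^iW_1||\mathcal D^{i'}W_2|\big\|_{L^2}\lesssim|W_1|_0\|W_2\|_m+\|W_1\|_m|W_2|_0\qquad(i+i'\le m).\tag{3.2}$$

It also gives $\|\mathcal F(z,W)\|_m\le C(|W|_0)\|W\|_m$ for smooth $\mathcal F$ with $\mathcal F(z,0)=0$.

The next lemma shows that commuting with $\mathcal D$ costs an arbitrarily small exponential rate, at every order.

**Lemma 3.2.** *Let $\mathcal A_0$ be a smooth time-independent endomorphism over $\mathcal S$ with $\langle\mathcal A_0W,W\rangle\le\lambda|W|^2$. For $m\ge0$ and $\delta>0$ there is a norm $\|\cdot\|_{m,\delta}$, equivalent to $\|\cdot\|_m$, such that every smooth solution of*

$$(\partial_T+\mathcal D_{v+Y})W=\mathcal A_0W+R$$

*satisfies*

$$\frac{\mathrm d}{\mathrm dT}\|W\|_{m,\delta}\le(\lambda+\delta+C|Y|_1)\|W\|_{m,\delta}+C\|R\|_m+C\min\big(\|Y\|_m|W|_1,\ \|Y\|_{m+1}|W|_0\big).$$

*Proof.* Let $i\le m$. By Lemma 3.1(a),

$$\mathcal D^i\mathcal D_vW=\mathcal D_v\mathcal D^iW+\Pi^{(i)}\mathcal D^iW+O\Big(\sum_{i'<i}|\mathcal D^{i'}W|\Big).\tag{3.3}$$

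Here $\Pi^{(i)}$ is the sum of the projections $\Pi_v$ acting on each of the $i$ derivative indices. It is nonnegative, so this term has a good sign. The commutator $[\mathcal D^i,\mathcal A_0]W$ is also of lower order.

The commutator $[\mathcal D^i,\mathcal D_Y]W$ consists of products $\mathcal D^{i_1}Y*\mathcal D^{i_2}W$ with $i_1+i_2\le i+1$ and $i_1,i_2\le i$. Denote by $\mathcal R$ the minimum in the statement. Applying (3.2) to the pair $(\mathcal DY,\mathcal DW)$ or to the pair $(\mathcal DY,W)$, we bound this commutator in $L^2$ by $C(|Y|_1\|W\|_m+\mathcal R)$.

By Lemma 3.1(c), the divergence of $\widehat v+\widehat Y$ is $O(|Y|_1)$. The $L^2$ energy identity thus gives

$$\frac{\mathrm d}{\mathrm dT}\|\mathcal D^iW\|_{L^2}\le\lambda\|\mathcal D^iW\|_{L^2}+C\sum_{i'<i}\|\mathcal D^{i'}W\|_{L^2}+C\big(|Y|_1\|W\|_m+\|R\|_m+\mathcal R\big).$$

Take $\|W\|_{m,\delta}=\sum_{i\le m}\eta^i\|\mathcal D^iW\|_{L^2}$. The lower order terms contribute at most $C\eta\|W\|_{m,\delta}$, and we choose $\eta$ with $C\eta\le\delta$. ∎

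## 4. The modified vector fields

Throughout this section we consider a smooth solution in CMCSH gauge on $[0,T_*)\times M$.

### 4.1. Construction

For $z\in\mathcal S$, solve the following system for a point $x(T)$ and two unit vectors $\omega(T)$, $v(T)$ at $x(T)$:

$$\dot x=A(\omega,q),\qquad\nabla_T\omega=\Pi_\omega B(\omega,q,\nabla q),\qquad\nabla_Tv=\Pi_vA(\omega,q),\tag{4.1}$$

with $(x,\omega)=(x,v)=z$ at $T=0$. Then $(x,\omega)=\Phi_T(z)$ is the light ray. The last equation keeps $\widetilde\Phi_T(z):=(x,v)$ on the leaf through $z$.

**Definition 4.1.** The solution is *caustic-free* if $\widetilde\Phi_T$ is a diffeomorphism of $\mathcal S$ for every $T<T_*$. In that case $\Psi_T:=\Phi_T\circ\widetilde\Phi_T^{-1}$ is a diffeomorphism of the form $(x,v)\mapsto(x,\omega(T,x,v))$. We denote its Jacobian by $J$, and we set

$$P=\omega-v,\qquad Y=A(\omega,q)-v,\qquad\mathbb T=\partial_T+\mathcal D_{v+Y}.$$

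The modified vector fields are

$$\mathrm d\Psi_T(\widehat Z)=Z^{\rm hor}+(\Pi_vZ+\mathcal D_ZP)^{\rm ver}.$$

Applying them to a function amounts to applying $\mathcal D$ to its composition with $\Psi_T$, which is how we shall use them.

Assume from now on that the solution is caustic-free. By construction, $\widetilde\Phi_T$ is the flow of $\widehat v+\widehat Y$. Hence, for every tensor $W$ on $\mathcal S$,

$$\mathbb T(W\circ\Psi)=\big((\partial_T+\nabla_{\mathbb X})W\big)\circ\Psi,\qquad\mathbb T\log J=-n\,\kappa\circ\Psi-\mathrm{div}\,\widehat Y.\tag{4.2}$$

The second identity follows from $J\circ\widetilde\Phi_T=\det\mathrm d\Phi_T/\det\mathrm d\widetilde\Phi_T$ and (2.8). By Lemma 3.1(c), it involves only derivatives of $P$ along the leaves.

**Lemma 4.2.** *We have $P|_{T=0}=0$ and*

$$\mathbb TP=-P+R_P,\qquad R_P=-\tfrac12|P|^2v-\Pi_v\big(A(\omega,q)-A(\omega,0)\big)+\Pi_\omega B(\omega,q,\nabla q).\tag{4.3}$$

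*Proof.* By (4.1), $\mathbb T\omega=\Pi_\omega B$ and $\mathbb Tv=\Pi_v\omega+\Pi_v(A(\omega,q)-\omega)$. Since $|v+P|=1$, we have $\langle P,v\rangle=-\frac12|P|^2$. Therefore $\Pi_v\omega=P+\frac12|P|^2v$. ∎

### 4.2. The once-differentiated Vlasov equation

Define

$$G=(G_1,G_2):=(\nabla^{\rm hor}\mathbf F,\ \partial_k\mathbf F)|_{\mathcal S},\qquad\widetilde G:=J\cdot G\circ\Psi .$$

By homogeneity, $F=-\langle v,G_2\rangle/(n+1)$.

**Lemma 4.3.** *There holds*

$$\mathbb T\widetilde G=\mathcal A_0\widetilde G+\mathcal A_1\widetilde G,\qquad\mathcal A_0(G_1,G_2):=-(\Pi_vG_2,\ \Pi_vG_1).\tag{4.4}$$

*Here $\mathcal A_1$ is a smooth function of $v$ and of $(P,\mathcal DP,q,\nabla q,\nabla^2q)$ which vanishes when these last arguments vanish. Moreover, for a smooth function $\mathcal W_1$,*

$$(\mathfrak m,\nabla\mathfrak m)=e^{-(n-1)T}\int_{\mathcal S_x}\mathcal W_1(\omega,u,\nabla u)\,\widetilde G\,\mathrm dv.\tag{4.5}$$

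*Proof.* We differentiate (2.6), written for $\mathbf F$. We use $[\partial_k,\nabla^{\rm hor}]=0$ and, since the curvature is $-1$,

$$[\nabla_a^{\rm hor},\nabla_b^{\rm hor}]\mathbf F=k_b\,\partial_{k_a}\mathbf F-k_a\,\partial_{k_b}\mathbf F .$$

On restriction to $\mathcal S$, the radial part $\kappa\,k\cdot\partial_k$ of the transport operator acts on $G_1$ and $G_2$ by their degrees of homogeneity. We obtain

$$(\partial_T+\nabla_{\mathbb X})G=\mathcal A(v,q,\nabla q,\nabla^2q)\,G,$$

with $\mathcal A$ smooth. When $q$ and its derivatives vanish, $A=k/|k|$ and $B=0$. Only $\partial_kA=\Pi_v$ and the curvature term then contribute, which gives $\mathcal A=\mathcal A_0$. By (4.2), equation (4.4) holds with

$$\mathcal A_1=\mathcal A(\omega,q,\nabla q,\nabla^2q)-\mathcal A_0-n\,\kappa\circ\Psi-\mathrm{div}\,\widehat Y .$$

For (4.5), differentiate (2.7) once using $\nabla^{\rm hor}$ and express $F$ through $G_2$. Then change variables by $\Psi_T$. Since $\Psi_T$ covers the identity of $M$, its Jacobian on each fibre is $J$. ∎

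### 4.3. Estimates for the Vlasov field

All nonlinear terms will be controlled by

$$\Theta(T):=\|q\|_{W^{2,\infty}}+\|\Sigma\|_{L^\infty}+|P|_1+e^{-(n-1)T}|\widetilde G|_0 .$$

Until the end of Section 5 we assume $\Theta\le\theta_0$. The small constant $\theta_0$ depends on $(M,\gamma)$, but **not** on the order of regularity. For odd $s\ge3$, define

$$\mathcal P_s=\|P\|_{s-1,1/8},\qquad\mathcal M_s=e^{-(n-1)T}\|\widetilde G\|_{s-2,1/8},$$

using the norms that Lemma 3.2 associates with (4.3) and (4.4).

**Proposition 4.4.** *We have $\|\mathfrak m\|_{L^\infty}\lesssim\Theta$ and*

$$\|\mathfrak m\|_{H^{s-1}}\lesssim\mathcal M_s+\Theta\big(\mathcal P_s+\|u\|_{H^s}\big),\tag{4.6}$$

$$\frac{\mathrm d}{\mathrm dT}\mathcal P_s\le-\tfrac78\mathcal P_s+C\|q\|_{H^s}+C\Theta\mathcal P_s,\tag{4.7}$$

$$\frac{\mathrm d}{\mathrm dT}\mathcal M_s\le-\tfrac78\mathcal M_s+C\Theta\big(\mathcal M_s+\mathcal P_s+\|q\|_{H^s}\big).\tag{4.8}$$

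*Proof.* The bounds on $\mathfrak m$ follow from (4.5), together with (3.1) and (3.2) for $m=s-2$. The Moser inequalities also give

$$|Y|_1+|\mathcal A_1|_0\lesssim\Theta,\qquad\|Y\|_{s-1}+\|\mathcal A_1\|_{s-2}\lesssim\mathcal P_s+\|q\|_{H^s},\qquad\|R_P\|_{s-1}\lesssim\Theta\mathcal P_s+\|q\|_{H^s}.$$

For (4.7), apply Lemma 3.2 to (4.3) with $\lambda=-1$ and $m=s-1$, using the first entry of the minimum.

For (4.8), apply it to (4.4) with $\lambda=1$ and $m=s-2$, using the second entry. The source satisfies

$$\|\mathcal A_1\widetilde G\|_{s-2}\lesssim\Theta\|\widetilde G\|_{s-2}+\big(\mathcal P_s+\|q\|_{H^s}\big)|\widetilde G|_0 .$$

Finally, multiply by $e^{-(n-1)T}$ and use $1+\frac18-(n-1)\le-\frac78$. ∎

**Proposition 4.5.** *We have*

$$\begin{aligned}\tfrac{\mathrm d}{\mathrm dT}|P|_0&\le(-1+C\Theta)|P|_0+C\|q\|_{W^{1,\infty}},\\ \tfrac{\mathrm d}{\mathrm dT}|\mathcal DP|_0&\le(-1+C\Theta)|\mathcal DP|_0+C|P|_0+C\|q\|_{W^{2,\infty}},\\ \tfrac{\mathrm d}{\mathrm dT}|\widetilde G|_0&\le(1+C\Theta)|\widetilde G|_0 .\end{aligned}$$

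*Proof.* The first and third inequalities follow from (4.3) and (4.4) along the flow $\widetilde\Phi_T$. For the second, commuting (4.3) once gives

$$\mathbb T\mathcal D_aP=-\mathcal D_aP-\big((\Pi_v)_a^b+\mathcal D_aY^b\big)\mathcal D_bP+\mathcal D_aR_P+O(|P|).$$

It remains to use $\Pi_v\ge0$ and $|\mathcal DR_P|\lesssim\Theta|P|_1+\|q\|_{W^{2,\infty}}$. ∎

## 5. Estimates for the metric

We write $s=2l+1\ge3$.

### 5.1. The lapse and the shift

**Lemma 5.1.** *There holds*

$$\|N-1\|_{H^{s+1}}+\|\beta\|_{H^{s+1}}\lesssim\|\mathfrak m\|_{H^{s-1}}+\Theta\big(\|u\|_{H^s}+\|\Sigma\|_{H^{s-1}}\big).$$

*Proof.* Let $\mathcal Q_g$ be the operator on the left of (2.3) or (2.4). For $g=\gamma$ it equals $-\Delta+n$ or $\Delta-(n-1)$, and both are isomorphisms from $H^2$ to $L^2$. If $\theta_0$ is small, it follows that $\|\phi\|_{H^2}\lesssim\|\mathcal Q_g\phi\|_{L^2}$.

Apply this bound to $(1-\Delta)^l\phi$ and estimate the commutator by the Moser inequality. This gives

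$$\|\phi\|_{H^{s+1}}\lesssim\|\mathcal Q_g\phi\|_{H^{s-1}}+\|\phi\|_{H^s}+\|u\|_{H^s}\|\phi\|_{W^{1,\infty}}.$$

In $H^{s-1}$, the right-hand sides of (2.3) and (2.4) are bounded by a constant times

$$\|\mathfrak m\|_{H^{s-1}}+\Theta\big(\|u\|_{H^s}+\|\Sigma\|_{H^{s-1}}\big)+\|N-1\|_{H^s}.$$

We treat $N-1$ first. Interpolating between $H^{s+1}$ and $L^2$ absorbs $\|N-1\|_{H^s}$, because the $H^2$ estimate gives $\|N-1\|_{L^2}\lesssim\|\rho\|_{L^2}+\Theta\|\Sigma\|_{L^2}$. The same argument then applies to $\beta$. ∎

### 5.2. The wave energy

On symmetric two-tensors, define the self-adjoint operator

$$Lu:=-\Delta u-nu+2(\mathrm{tr}\,u)\gamma .$$

**Lemma 5.2.** $L\ge0$.

*Proof.* The operator $L$ preserves the splitting into pure trace and trace-free parts. On the first it equals $-\Delta+n$. On the second we use Koiso's identity [Koi78]. For trace-free $u$, commuting derivatives gives $[\nabla^a,\nabla_b]u_{ac}=-nu_{bc}$. Integrating by parts twice, we obtain

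$$\int_M|\nabla u|^2=\int_M\Big(\tfrac12|\nabla_au_{bc}-\nabla_bu_{ac}|^2+|\mathrm{div}\,u|^2+n|u|^2\Big).\qquad∎$$

Set $w=2\Sigma+u$. By (2.1), (2.2) and (2.5),

$$\begin{aligned}(\partial_T-\nabla_\beta+1)u&=Nw+R_1,\\(\partial_T-\nabla_\beta+n-2)w&=-Lu+(Ng^{ab}-\gamma^{ab})\nabla_a\nabla_bu+R_2,\end{aligned}\tag{5.1}$$

where

$$(R_1)_{ab}=(N-1)(2g-u)_{ab}+g_{cb}\nabla_a\beta^c+g_{ac}\nabla_b\beta^c .$$

Each term of $R_2$ either contains a factor among $N-1$, $\nabla N$, $\nabla^2N$, $\nabla\beta$, $S$, or is at least quadratic in $(u,\nabla u,\Sigma)$. Lemma 5.1 therefore gives

$$\|R_1\|_{H^s}+\|R_2\|_{H^{s-1}}\lesssim\|\mathfrak m\|_{H^{s-1}}+\Theta\big(\|u\|_{H^s}+\|w\|_{H^{s-1}}\big).\tag{5.2}$$

Let $u_l=(L+1)^lu$ and $w_l=(L+1)^lw$, and define

$$\mathcal E_s^2:=\int_M\Big(|w_l|^2+g^{ab}\langle\nabla_au_l,\nabla_bu_l\rangle-n|u_l|^2+2(\mathrm{tr}\,u_l)^2+\tfrac1{16}|u_l|^2\Big).$$

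Then

$$\mathcal E_s^2=\|w_l\|_{L^2}^2+\big\langle(L+\tfrac1{16})u_l,u_l\big\rangle_{L^2}+O(\Theta)\|u_l\|_{H^1}^2,$$

with an implied constant independent of $s$. By Lemma 5.2 and elliptic regularity, $\mathcal E_s$ is thus equivalent to $\|u\|_{H^s}+\|\Sigma\|_{H^{s-1}}$ when $\theta_0$ is small.

**Proposition 5.3.** *There holds*

$$\frac{\mathrm d}{\mathrm dT}\mathcal E_s\le-\tfrac78\mathcal E_s+C\|\mathfrak m\|_{H^{s-1}}+C\Theta\mathcal E_s .$$

*Proof.* Apply $(L+1)^l$ to (5.1). It commutes with $L$. We estimate its commutators with $\nabla_\beta$, $N$ and $(Ng^{ab}-\gamma^{ab})\nabla_a\nabla_b$ in $H^1$ for the first equation and in $L^2$ for the second. By the Moser inequality, they are bounded by

$$C\Theta\big(\|q\|_{H^s}+\|w\|_{H^{s-1}}\big).$$

Hence $(u_l,w_l)$ solves (5.1) with remainders bounded in $H^1\times L^2$ by the right-hand side of (5.2).

We now differentiate $\mathcal E_s^2$. Since $\|\partial_Tg\|_{L^\infty}\lesssim\Theta$, the terms containing $\partial_Tg$ are $O(\Theta)\mathcal E_s^2$. After an integration by parts, so are the terms containing $\nabla_\beta$. The other top order terms cancel up to the same error:

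$$\int_M\Big(\langle w_l,Ng^{ab}\nabla_a\nabla_bu_l\rangle+g^{ab}\langle\nabla_a(Nw_l),\nabla_bu_l\rangle\Big)=-\int_MN(\nabla_ag^{ab})\langle w_l,\nabla_bu_l\rangle .$$

In the remaining terms we may replace $N$ by $1$. We find

$$\frac12\frac{\mathrm d}{\mathrm dT}\mathcal E_s^2\le-\mathcal E_s^2-(n-3)\|w_l\|_{L^2}^2+\tfrac1{16}\langle u_l,w_l\rangle_{L^2}+C\Theta\mathcal E_s^2+C\|\mathfrak m\|_{H^{s-1}}\mathcal E_s .$$

To conclude, note that $L\ge0$ implies

$$\tfrac1{16}|\langle u_l,w_l\rangle_{L^2}|\le\tfrac18\big(\|w_l\|_{L^2}^2+\tfrac1{16}\|u_l\|_{L^2}^2\big)\le\big(\tfrac18+C\Theta\big)\mathcal E_s^2.\qquad∎$$

## 6. Decay of the total energy and global existence

Let $s_0$ be the smallest odd integer larger than $n/2+2$.

**Proposition 6.1.** *Let $\varepsilon_0>0$ be sufficiently small. Consider smooth data in CMCSH gauge at $T=0$ with*

$$\|u\|_{H^{s_0}}+\|\Sigma\|_{H^{s_0-1}}+\|F\|_{H^{s_0-1}(\mathcal S)}+\|F\|_{C^1(\mathcal S)}\le\varepsilon_0.\tag{6.1}$$

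*Then the solution exists for all $T\ge0$ and is caustic-free. Moreover $\Theta\lesssim\varepsilon_0e^{-3T/4}$, and for every $s\in\mathbb N$ there is $C_s$, depending on the data, with*

$$\|q\|_{H^s}+\|\Sigma\|_{H^s}+\|P\|_s\le C_se^{-3T/4}.\tag{6.2}$$

*Proof.* **The total energy.** For odd $s\ge3$, put $\mathcal N_s=\mathcal M_s+\eta\,\mathcal E_s+\eta^2\mathcal P_s$, where $\eta>0$ is to be chosen. Suppose that $\Theta\le\theta_0$. By (4.6) and Lemma 5.1,

$$\|\mathfrak m\|_{H^{s-1}}+\|q\|_{H^s}\lesssim\mathcal M_s+\mathcal E_s+\Theta\mathcal P_s,\qquad \|\mathfrak m\|_{H^{s-1}}\lesssim\mathcal M_s+\Theta(\mathcal E_s+\mathcal P_s).$$

The linear couplings in (4.7), (4.8) and Proposition 5.3 are therefore triangular, and

$$\frac{\mathrm d}{\mathrm dT}\mathcal N_s\le-\tfrac78\mathcal N_s+C\eta\,\mathcal M_s+C\eta^2(\mathcal E_s+\mathcal M_s)+C_\eta\Theta\,\mathcal N_s .$$

Choosing $\eta=\eta(s)$ small, we obtain

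$$\frac{\mathrm d}{\mathrm dT}\mathcal N_s\le\big(-\tfrac34+C\Theta\big)\mathcal N_s.\tag{6.3}$$

**The bootstrap.** At $T=0$ we have $P=0$ and $\widetilde G=G$. Since $H^{s_0-1}$ is an algebra, (2.3) and (2.4) give $\|N-1\|_{H^{s_0+1}}+\|\beta\|_{H^{s_0+1}}\lesssim\varepsilon_0$ initially. Thus $\Theta(0)+\mathcal N_{s_0}(0)\lesssim\varepsilon_0$.

Let $[0,T_*)$ be the largest interval on which there is a smooth caustic-free solution with

$$\Theta(T)\le\sqrt{\varepsilon_0}\,e^{-T/2}.$$

By Proposition A.1(a), $T_*>0$. On this interval, (6.3) gives

$$\mathcal N_s(T)\lesssim\mathcal N_s(0)\,e^{-3T/4}\qquad\text{for every odd }s\ge3.\tag{6.4}$$

Taking $s=s_0$ and using Sobolev embedding, we get $\|q\|_{W^{2,\infty}}+\|\Sigma\|_{L^\infty}\lesssim\varepsilon_0e^{-3T/4}$. Proposition 4.5 then yields

$$|P|_1\lesssim\varepsilon_0e^{-3T/4},\qquad|\widetilde G|_0\lesssim\varepsilon_0e^{T}.$$

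Hence $\Theta\lesssim\varepsilon_0e^{-3T/4}$, which improves the bootstrap assumption.

**Continuation.** Suppose that $T_*<\infty$. By (6.4) and Proposition A.1(a), the solution extends smoothly beyond $T_*$. By Lemma 3.1(c),

$$\big|\log\det\mathrm d\widetilde\Phi_T\big|\lesssim\int_0^T\Theta\lesssim\varepsilon_0\qquad(T<T_*).\tag{6.5}$$

So $\widetilde\Phi_T$ is a local diffeomorphism for $T$ near $T_*$. It is then a covering of the closed manifold $\mathcal S$ that is homotopic to the identity, hence a diffeomorphism. Since $\Theta$ is continuous, this contradicts the maximality of $T_*$. Thus $T_*=\infty$, and (6.2) follows from (6.4). ∎

**Corollary 6.2.** *These solutions are future causally geodesically complete.*

*Proof.* The slices are compact, so $T\to\infty$ along every future inextendible causal geodesic. Let $\tau$ be an affine parameter, and write the tangent vector as $\mathsf E\nu+Z$, with $Z$ tangent to the slice and $|Z|_{\bar g}\le\mathsf E$. Then

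$$\frac{\mathrm d\mathsf E}{\mathrm d\tau}=-e^T(g+\Sigma)(Z,Z)-\mathsf E\,Z(\log N),\qquad\frac{\mathrm dT}{\mathrm d\tau}=\frac{\mathsf E}{e^TN}.$$

Since $g+\Sigma\ge0$, we get $\mathrm d\log\mathsf E/\mathrm dT\le|\mathrm dN|_g$, which is integrable in $T$. Therefore $\mathsf E$ is bounded and $\tau\to\infty$. ∎

## 7. Isotropisation and decay rates

We consider a solution given by Proposition 6.1. Since $|\kappa|\lesssim\Theta$, the functions $\alpha_T$ converge uniformly to a continuous function $\alpha_\infty$, with error $O(e^{-3T/4})$. We write $\langle\phi\rangle$ for the mean of $\phi$ over $\mathcal S$.

### 7.1. Mixing for the perturbed flow

We use the exponential mixing of the geodesic flow [Moo87, Liv04]. There is $\mu>0$, depending only on $(M,\gamma)$, such that for $T\ge0$,

$$\Big|\int_{\mathcal S}\phi_1\,(\phi_2\circ\Phi^0_T)\,\mathrm d\sigma-\langle\phi_2\rangle\int_{\mathcal S}\phi_1\,\mathrm d\sigma\Big|\lesssim e^{-\mu T}\|\phi_1\|_{C^1}\|\phi_2\|_{C^1}.\tag{7.1}$$

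**Proposition 7.1.** *Let $\iota\in\{0,1\}$ and $\psi_0\in C^\infty(\mathcal S)$. Let $\psi(T)\,\mathrm d\sigma$ be the push-forward of $e^{\iota\alpha_T}\psi_0\,\mathrm d\sigma$ by $\widetilde\Phi_T$. Then*

$$|\psi(T)|_0\lesssim1,\qquad\|\psi(T)\|_m\lesssim e^{\delta T}\quad\text{for all }m\ge0,\ \delta>0.\tag{7.2}$$

*Moreover, there is $c_1\in(0,\frac12)$, depending only on $(M,\gamma)$, such that*

$$\Big|\int_{\mathcal S}\psi(T)\,\phi\,\mathrm d\sigma-\langle\phi\rangle\int_{\mathcal S}e^{\iota\alpha_\infty}\psi_0\,\mathrm d\sigma\Big|\lesssim e^{-c_1T}\|\phi\|_{C^1}.\tag{7.3}$$

*Proof.* The density satisfies $\mathbb T\psi=\zeta\psi$, with $\zeta=\iota\,\kappa\circ\Psi-\mathrm{div}\,\widehat Y$. By Proposition 6.1,

$$|\zeta|_0+|Y|_1+\|\zeta\|_m+\|Y\|_{m+1}\lesssim e^{-3T/4}.$$

The first bound in (7.2) follows along characteristics. The second follows from Lemma 3.2 with $\mathcal A_0=0$.

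Next we write the equation as

$$(\partial_T+\mathbb X_0)\psi=-\mathcal D_Y\psi+\zeta\psi .$$

The right-hand side contains only derivatives along the leaves. By (7.2) with $\delta=\frac14$, its $L^2$ norm is $O(e^{-T/2})$. Since $\Phi^0$ preserves $\sigma$,

$$\big\|\psi(T)-\psi(T_1)\circ\Phi^0_{T_1-T}\big\|_{L^2}\lesssim e^{-T_1/2}\qquad(0\le T_1\le T).\tag{7.4}$$

We also need a crude bound in the transverse directions. As $q\to0$ in $C^3$, for large times the vector field of (4.1) is bounded in $C^2$ by a constant depending only on $(M,\gamma)$. By Grönwall's inequality, the $C^2$ norms of $\widetilde\Phi_T$ and $\alpha_T$ grow at most at a fixed exponential rate. By (6.5), the same holds for the $C^1$ norm of $\widetilde\Phi_T^{-1}$. The formula

$$\psi(T)=\frac{e^{\iota\alpha_T}\psi_0}{\det\mathrm d\widetilde\Phi_T}\circ\widetilde\Phi_T^{-1}$$

then gives $\|\psi(T)\|_{C^1}\lesssim e^{C_1T}$, with $C_1$ depending only on $(M,\gamma)$.

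Finally, $\int\psi(T_1)\,\mathrm d\sigma=\int e^{\iota\alpha_\infty}\psi_0\,\mathrm d\sigma+O(e^{-3T_1/4})$. Combining this with (7.4) and (7.1), we bound the left-hand side of (7.3) by

$$C\big(e^{-T_1/2}+e^{C_1T_1-\mu(T-T_1)}\big)\|\phi\|_{C^1}.$$

Choose $T_1=\mu T/(\mu+C_1+\frac12)$, which makes the two exponents equal. ∎

### 7.2. Proof of Theorem 1.2

By Proposition A.1(b), the solutions of Theorem 1.1 are covered by Proposition 6.1.

**The energy-momentum tensor.** By (2.8), $F(T)\,\mathrm d\sigma$ is the push-forward of $e^{\alpha_T}F(0)\,\mathrm d\sigma$ by $\Phi_T=\Psi_T\circ\widetilde\Phi_T$. Take $\iota=1$ and $\psi_0=F(0)$ in Proposition 7.1. Then (2.7) becomes

$$e^{(n-1)T}\mathfrak m=\int_{\mathcal S_x}\psi\,\mathcal W(\omega,g)\,\mathrm dv.$$

Define

$$\rho_\infty=\frac1{\mathrm{vol}(M)}\int_{\mathcal S}e^{\alpha_\infty}F(0)\,\mathrm d\sigma,\qquad\mathfrak d=e^{(n-1)T}\mathfrak m-\rho_\infty\big(1,0,\tfrac1n\gamma\big).$$

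By (3.1), (3.2), (6.2) and (7.2), we have $\|\mathfrak d\|_{H^m}\lesssim e^{\delta T}$ for all $m$ and $\delta>0$.

On the other hand, $\mathcal W(\omega,g)=\mathcal W(v,\gamma)+O(e^{-3T/4})$ uniformly, and

$$\int_{\mathcal S_x}\mathcal W(v,\gamma)\,\mathrm dv=|\mathbb S^{n-1}|\big(1,0,\tfrac1n\gamma\big).$$

Testing $\mathfrak d$ against $C^1$ tensors on $M$ and using (7.3), we obtain $\|\mathfrak d\|_{H^{-m_0}}\lesssim e^{-c_1T}$ for a fixed integer $m_0>n/2+1$. Interpolation, with $m=4s+3m_0$ and $\delta=c_1$, gives

$$\|\mathfrak d\|_{H^s}\lesssim\|\mathfrak d\|_{H^{-m_0}}^{3/4}\|\mathfrak d\|_{H^m}^{1/4}\lesssim e^{-c_1T/2}.$$

This is (1.4) with $c_0=c_1/2$.

**The distribution function.** Write $f=f(T,z,r)$ with $r=|k|$. Let $\chi\in C_c^\infty(0,\infty)$ and $\phi\in C^1(\mathcal S)$. By Liouville's theorem,

$$\iint f(T)\,\chi\,\phi\;r^{n-1}\mathrm dr\,\mathrm d\sigma=\iint f(0,z,r)\,\chi\big(re^{\alpha_T(z)}\big)\,\phi(\Phi_Tz)\;r^{n-1}\mathrm dr\,\mathrm d\sigma .$$

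Up to an error $o(1)$, we may replace $\alpha_T$ by $\alpha_\infty$. Since $|P|_0\to0$, we may also replace $\Phi_T$ by $\widetilde\Phi_T$. The integral becomes $\int\psi_0\,(\phi\circ\widetilde\Phi_T)\,\mathrm d\sigma$, with the continuous function

$$\psi_0(z)=\int_0^\infty f(0,z,r)\,\chi\big(re^{\alpha_\infty(z)}\big)\,r^{n-1}\mathrm dr .$$

By (7.3) with $\iota=0$, and uniform approximation of $\psi_0$ by smooth functions, it tends to $\langle\phi\rangle\int\psi_0\,\mathrm d\sigma$. This limit equals $\iint f_\infty\,\chi\,\phi\;r^{n-1}\mathrm dr\,\mathrm d\sigma$, where

$$f_\infty(r)=\big\langle e^{-n\alpha_\infty}f(0,\cdot\,,re^{-\alpha_\infty})\big\rangle .$$

The products $\chi\phi$ span a dense subspace of test functions, and $f(T)$ is bounded on compact sets uniformly in $T$. The convergence therefore holds for all test functions in $C_c(T^*M\setminus0)$. ∎

### 7.3. Proof of Theorem 1.1

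Proposition A.1(b), Proposition 6.1 and Corollary 6.2 give a future complete solution on $[0,\infty)\times M$. In the maximal development, every point to the future of $\{T=0\}$ lies on a causal geodesic issuing from that slice. By completeness, our solution is therefore the whole future of the slice. It remains to prove (1.3).

By (1.4), $\mathfrak m=O(e^{-2T})$ in every $H^s$. Lemma 5.1 and (6.2) then give $(N-1,\beta)=O(e^{-3T/2})$ in every $H^s$. By (5.1), the pair $(U,V)=e^T(u_l,w_l)$ satisfies

$$\partial_TU=V+O(e^{-T/2}),\qquad\partial_TV+(n-3)V+LU=O(e^{-T/2}),$$

with errors measured in $H^1$. Since $L\ge0$, the quantity $\big(\|V\|_{L^2}^2+\langle LU,U\rangle_{L^2}\big)^{1/2}$ has derivative at most $Ce^{-T/2}$, so it is bounded. The first equation then gives $\|U\|_{L^2}\lesssim1+T$. As $l$ is arbitrary, this proves the first estimate of (1.3).

The right-hand side of (2.3) is now $O((1+T)^2e^{-2T})$ in every $H^s$. Elliptic regularity gives the same bound for $N-1$, and then for $\beta$ through (2.4). ∎

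### 7.4. Proof of Corollary 1.3

For an FLRW solution, $F$ is a constant $F_*$, and the Hamiltonian constraint reads

$$\dot a^2=1+\frac{2|\mathbb S^{n-1}|F_*}{n(n-1)}\,a^{1-n}.$$

Hence $a\to\infty$ and $\dot a\to1$. The system (EV) is invariant under $(\bar g,f)\mapsto(\lambda^2\bar g,\lambda^{n-1}f)$ for constants $\lambda>0$. With $\lambda=1/a(t_1)$, the data at time $t_1$ become

$$\big(\gamma,\ \dot a(t_1)\gamma,\ a(t_1)^{1-n}f_*\big).$$

For large $t_1$, they satisfy (1.2) with $\varepsilon/2$ in place of $\varepsilon$. By Cauchy stability up to time $t_1$, every sufficiently close solution satisfies (1.2) after the same rescaling. ∎

## Appendix A. Local theory in CMCSH gauge

We use the following classical facts [CB71, Rin13]; for the massless case see [Sve12, Paper B]. Smooth data on a closed manifold, with $f_0$ compactly supported in $T^*M\setminus0$, have a unique smooth maximal globally hyperbolic development. On compact time intervals, this development depends continuously on the data in high Sobolev norms.

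The support assumption can be removed. The tensor $\mathrm T[f]$ depends only on $\mathbf F$, which solves a closed equation. We may therefore replace $f_0$ by $\chi(|k|)F_0$, where $0\le\chi\in C_c^\infty(0,\infty)$ and $\int\chi\,r^n\mathrm dr=1$. We solve for the metric, and then recover $f$ by transporting the original $f_0$.

The passage to the gauge is standard; compare [AM03, AF20, FU24].

**Proposition A.1.**

(a) *Smooth data in CMCSH gauge with $\|u\|_{L^\infty}$ small launch a smooth local solution in this gauge. The solution extends beyond $T_*<\infty$ if, on $[0,T_*)$, the norm $\|q\|_{W^{2,\infty}}$ remains small and every Sobolev norm of $(q,\Sigma)$ remains bounded.*

(b) *Given $\varepsilon_0>0$, there are $s_*$ and $\varepsilon$ such that the development of any data satisfying (1.2) contains a Cauchy hypersurface carrying CMCSH data that satisfy (6.1).*

*Proof.* The linearised mean curvature operator of a hypersurface is $-\Delta_g+|K|^2+\mathrm{Ric}(\nu,\nu)$. It is invertible here, because $K\neq0$ and $\mathrm{Ric}(\nu,\nu)\ge0$. The linearisation of the harmonic map equation is $\mathcal B_g$, which is invertible for $g$ close to $\gamma$.

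(a) The implicit function theorem gives hypersurfaces of mean curvature $ne^{-T}$ for $T$ near the initial time, together with their harmonic identifications with $(M,\gamma)$. They form a foliation, since the solution of (2.3) is positive by the maximum principle.

Under the stated bounds, (2.8) shows that all derivatives of $F$ on $\mathcal S$ stay bounded on $[0,T_*)$. Differentiating (2.1)–(2.4) and (2.8) in time bounds all time derivatives as well. The solution thus extends smoothly to $T=T_*$, and we solve locally from that slice. The equations determine all time derivatives from the data, so the two solutions join smoothly.

(b) By Cauchy stability, the development is as close as we wish to Milne in $C^{s_0+3}$ near $t=1$, provided that $s_*$ is large and $\varepsilon$ is small. The implicit function theorem gives a nearby hypersurface of mean curvature $n$ and a harmonic identification close to the identity. The induced data, including $F$, are then small in the norms of (6.1). ∎

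## References

[AF20] L. Andersson, D. Fajman, *Nonlinear stability of the Milne model with matter*, Comm. Math. Phys. 378 (2020).

[AM03] L. Andersson, V. Moncrief, *Elliptic-hyperbolic systems and the Einstein equations*, Ann. Henri Poincaré 4 (2003).

[AM04] L. Andersson, V. Moncrief, *Future complete vacuum spacetimes*, in: The Einstein Equations and the Large Scale Behavior of Gravitational Fields, Birkhäuser, 2004.

[AM11] L. Andersson, V. Moncrief, *Einstein spaces as attractors for the Einstein flow*, J. Differential Geom. 89 (2011).

[Ano67] D. V. Anosov, *Geodesic flows on closed Riemannian manifolds of negative curvature*, Trudy Mat. Inst. Steklov 90 (1967).

[Bar21] H. Barzegar, *Future attractors of Bianchi types II and V cosmologies with massless Vlasov matter*, Class. Quantum Grav. 38 (2021).

[BF20] H. Barzegar, D. Fajman, *Stable cosmologies with collisionless charged matter*, arXiv:2012.14241.

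[BFJST21] L. Bigorgne, D. Fajman, J. Joudioux, J. Smulevici, M. Thaller, *Asymptotic stability of Minkowski space-time with non-compactly supported massless Vlasov matter*, Arch. Ration. Mech. Anal. 242 (2021).

[BV25] L. Bigorgne, R. Velozo Ruiz, *Relatively non-degenerate integrated decay estimates for massless Vlasov fields on Schwarzschild spacetimes*, arXiv preprint, 2025.

[CB71] Y. Choquet-Bruhat, *Problème de Cauchy pour le système intégro-différentiel d'Einstein–Liouville*, Ann. Inst. Fourier 21 (1971).

[CHR24] Y. Chaubet, D. Han-Kwan, G. Rivière, *Nonlinear chaotic Vlasov equations*, arXiv:2407.04426.

[CSS96] N. Cornish, D. Spergel, G. Starkman, *Does chaotic mixing facilitate Ω<1 inflation?*, Phys. Rev. Lett. 77 (1996).

[FU24] D. Fajman, L. Urban, *On the past maximal development of near-FLRW data for the Einstein scalar-field Vlasov system*, arXiv:2402.08544.

[FU26] D. Fajman, L. Urban, *Landau damping on expanding backgrounds*, arXiv:2604.14911.

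[HL24] C. Huneau, J. Luk, *High-frequency solutions to the Einstein equations*, Class. Quantum Grav. 41 (2024).

[JTV21] J. Joudioux, M. Thaller, J. A. Valiente Kroon, *The conformal Einstein field equations with massless Vlasov matter*, Ann. Inst. Fourier 71 (2021).

[Koi78] N. Koiso, *Non-deformability of Einstein metrics*, Osaka J. Math. 15 (1978).

[Liv04] C. Liverani, *On contact Anosov flows*, Ann. of Math. 159 (2004).

[LMP82] C. Lockhart, B. Misra, I. Prigogine, *Geodesic instability and internal time in relativistic cosmology*, Phys. Rev. D 25 (1982).

[Moo87] C. C. Moore, *Exponential decay of correlation coefficients for geodesic flows*, MSRI Publ. 6, Springer, 1987.

[Rin13] H. Ringström, *On the Topology and Future Stability of the Universe*, Oxford University Press, 2013.

[Sve12] C. Svedberg, PhD thesis, KTH Stockholm, 2012. Paper B: *Non-linear wave equations coupled to generalized massive-massless Vlasov equations*.

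[Tay17] M. Taylor, *The global nonlinear stability of Minkowski space for the massless Einstein–Vlasov system*, Ann. PDE 3 (2017).

[Tay24] M. Taylor, *Future stability of expanding spatially homogeneous FLRW solutions of the spherically symmetric Einstein–massless Vlasov system with spatial topology $\mathbb R^3$*, J. Math. Phys. 65 (2024).

[VV23] A. Velozo Ruiz, R. Velozo Ruiz, *Decay properties of Vlasov fields on non-trapping asymptotically hyperbolic manifolds*, arXiv:2312.13496.
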